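# The separativity and dichotomy problems for C\*-algebras of real rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable unital C\*-algebra D embeds in a C\*-algebra of real rank zero in which no new comparisons hold between projections, or between positive elements, of D. The larger algebra can be taken simple when D is simple. It follows that exchange rings need not be separative. It also follows that a simple C\*-algebra of real rank zero can contain both a finite and an infinite projection, or be stably finite without strict comparison. The same method gives a C\*-version of Bergman's theorem on universal isomorphisms, which proves a conjecture of Ara and Goodearl.

## 1. Introduction

Let V(A) be the monoid of Murray–von Neumann classes of projections in matrices over A. Write x ≤ y if x+z = y for some z. A unital C\*-algebra has *real rank zero* if the invertible self-adjoint elements are dense in the self-adjoint elements. Equivalently, it is an exchange ring [AGOP, Theorem 7.2]. It is *separative* if 2x = x+y = 2y implies x = y in V(A).

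We answer the following three questions negatively.

* **Separativity** [AGOP, AGOR]. Is every exchange ring, or at least every C\*-algebra of real rank zero, separative?
* **Dichotomy** [R1], [STW, Problem XXIX]. Is every simple C\*-algebra of real rank zero stably finite or purely infinite?
* **Comparison.** Does every simple C\*-algebra of real rank zero have strict comparison?

### Previous results

All three questions for real rank zero are recorded as open in September 2026 in [ABCPV, Chapter 1]. That work realizes a large class of monoids by exchange rings, all of them separative and unperforated.

Without real rank zero, Villadsen constructed simple algebras with perforated K₀ [V1] and with higher stable rank [V2]. Rørdam constructed a simple nuclear algebra with a finite and an infinite projection [R1], and showed that it does not have real rank zero [R2]. The recent example of [X] has a projectionless hereditary subalgebra, so it does not have real rank zero either.

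Non-separative refinement monoids [W] and type semigroups [AE] are known. Separativity forces the stable rank of an exchange ring to be 1, 2 or ∞ [AGOP]. It also implies Zhang's conjecture that K₁(A) = U(A)/U₀(A) in real rank zero [AGOR].

### New results

Write ≾ for Cuntz subequivalence and sr for stable rank.

**Theorem A.** Every separable unital C\*-algebra D is a unital subalgebra of a separable C\*-algebra A of real rank zero such that:

1. V(D) → V(A) is injective, and if x, y ∈ V(D) satisfy x ≤ y in V(A), then x ≤ y in V(D);
2. if positive matrices a, b over D satisfy a ≾ b over A, then a ≾ b over D;
3. sr(A) ≥ sr(D);
4. every unitary of A is homotopic to a unitary of D;
5. every tracial state of D extends to a tracial state of A.

If D is simple, A can be chosen simple.

**Theorem B.** Let R, S be nonzero projections in matrices over a separable unital C\*-algebra D. Let D⟨u⟩ be the universal C\*-algebra generated by a unital copy of D and the entries of a matrix u with u\*u = R and uu\* = S. Then D embeds in D⟨u⟩, and the natural map
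$$V(D)/([R]=[S])\longrightarrow V(D\langle u\rangle)$$
is an isomorphism.

For algebras over a field, Theorem B is due to Bergman [B, Theorem 5.2]. It implies the conjecture of Ara and Goodearl [AG, §7] on the monoid of a separated graph C\*-algebra (Corollary 6.2). The case of ordinary graphs is in [AMP].

**Theorem C.** There are separable unital C\*-algebras A of real rank zero of each of the following kinds.

1. V(A) contains a prescribed countable conical commutative monoid with order unit. In particular, A can be non-separative.
2. A is simple and finite, while M₂(A) is infinite. This A is neither stably finite nor purely infinite, and is not separative.
3. A is simple and has a tracial state, and K₀(A) is not weakly unperforated. This A fails strict comparison, even for projections.
4. A is simple, has a tracial state, and has stable rank greater than one.
5. sr(A) is any prescribed positive integer.
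6. U(A) is connected but K₁(A) ≠ 0. Thus Zhang's conjecture is false.

We do not claim that these algebras are nuclear. We do not settle the separativity problem for von Neumann regular rings.

### Method

Abrams and Hazrat [AH] realize conical sandpile monoids by imposing each toppling relation through one of Bergman's universal isomorphisms. The point is that a universal construction creates only the relations one asks for. The sandpile monoid ⟨x | 3x = 2x⟩ is already non-separative. We establish this principle for C\*-algebras, both for universal unitaries and for the universal projections that produce real rank zero.

Bergman's normal forms do not survive completion, so we replace them by two steps. First, a Hahn–Banach argument converts an inequality in the universal algebra into a quadratic inequality over D in finitely many auxiliary variables. This step is modelled on the S-procedure of control theory and on noncommutative Positivstellensätze such as [HMP]. Second, we remove the auxiliary variables one at a time by completing the square. In Theorem B, each removal performs at most one legal toppling. In Theorem A, no toppling is needed.

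## 2. Preliminaries

Except in Corollary 6.2, all C\*-algebras, homomorphisms and representations are unital. D is always separable, and ideals are closed.

Let P ∈ Mₘ(D) and Q ∈ Mₙ(D) be projections. A *map* w: P → Q *over D* is an element of QM_{n×m}(D)P. Identity maps are written 1, and (s; t) denotes a column. For self-adjoint T: P → P, write T ≫ 0 if T ≥ δ1 for some δ > 0.

A map w is left invertible exactly when w\*w ≫ 0. It then has the cokernel projection
$$\operatorname{coker}w=1-w(w^*w)^{-1}w^*,$$
and [P]+[coker w] = [Q]. The class [coker w] is constant along paths of left invertible maps. It is unchanged by composition with invertible maps.

If T ≫ 0 and J is left invertible, then J\*TJ ≫ 0. We call this *compressing by J*. For a representation of D on ℋ, write Pℋ for the range of P in ℋᵐ.

**Lemma 2.1.** Let 𝒞 be a convex cone of self-adjoint maps X → X over D, containing 0 and containing no T ≫ 0. Then there are a representation of D on a separable Hilbert space ℋ and a unit vector ξ ∈ Xℋ with ⟨Tξ,ξ⟩ ≤ 0 for all T ∈ 𝒞.

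*Proof.* Separate 𝒞 from the open convex cone {T ≫ 0}. This gives a state φ of XMₘ(D)X which is nonpositive on 𝒞. Apply the GNS construction to the state φ(X·X) of Mₘ(D). Every representation of Mₘ(D) is the amplification of one of D. ∎

### Programs

Suppose E ⊃ D is generated by D and the entries of a self-adjoint set 𝒱 of maps over E between projections over D. We will use 𝒱 = {p} and 𝒱 = {u, u\*}.

A *program of length n* on a projection P over D consists of maps vᵢ: Zᵢ → Yᵢ in 𝒱 and maps ℓᵢ: X_{i−1} → Zᵢ over D, for 1 ≤ i ≤ n, where
$$X_i=P\oplus Y_1\oplus\dots\oplus Y_i .$$
Let y₀, y₁, …, yₙ be the coordinate maps of Xₙ. We also regard a map defined on Xᵢ as a map on Xₙ that ignores the later coordinates. There is a unique map Γₙ: P → Xₙ over E with
$$y_0\Gamma_n=1,\qquad y_i\Gamma_n=v_i\ell_i\Gamma_n\quad(1\le i\le n).$$
It is left invertible. We use two facts.

**(P1)** The maps WΓₙ, for all programs and all W: Xₙ → Q over D, are dense in the maps P → Q over E.

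Indeed, finite sums of products d_k v_k ⋯ d₁v₁d₀, with the dⱼ over D and the vⱼ in 𝒱, are dense. Use one step of the program for each occurrence of an element of 𝒱.

**(P2)** In a representation of E, if ξ ∈ Xₙℋ satisfies yᵢξ = vᵢℓᵢξ for 1 ≤ i ≤ n, then ξ = Γₙy₀ξ.

This follows by induction on the coordinates.

### Conservative inclusions

Let G: P⊕Q → P⊕Q be a self-adjoint map over D. For maps s: X → P and t: X → Q, put
$$G[s,t]=(s;t)^*G\,(s;t).$$
We say that w: P → Q *solves* G if G[1,w] ≫ 0. The solutions form an open set.

**Definition.** An inclusion D ⊂ E is *conservative* if, for all P, Q and G over D, every solution over E is joined by a path of solutions to a solution over D.

**Lemma 2.2.** A composite of conservative inclusions is conservative. If E = lim Eₖ is a sequential inductive limit and D → Eₖ are compatible conservative inclusions, then D → E is a conservative inclusion. The connecting maps need not be injective.

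*Proof.* For the first claim, concatenate paths. For the second, D → E is isometric. A solution over E is joined by a segment of solutions to the image of a map w over some Eₖ. Since G[1,w] ≫ 0 in the limit, this already holds in some Eₗ. Now use that D ⊂ Eₗ is conservative. ∎

**Lemma 2.3.** A conservative inclusion D ⊂ A has properties (1)–(4) of Theorem A.

*Proof.* (1) and (4). Use the inequality w\*w ≫ 0. An isometry P → Q over A is joined, through left invertible maps, to a left invertible map w over D. Hence [P] ≤ [Q] in V(D). If the isometry is unitary, the cokernel vanishes along the whole path. Then w is invertible and [P] = [Q] in V(D). Taking P = Q = 1 and polar decompositions gives (4).

(2) Suppose a ≾ b over A, and let ε > 0. The inequality ε − a + w\*bw ≫ 0 has a solution over A, and hence one over D. Multiplying on both sides by c = (a−ε)₊ gives c³ ≤ cw\*bwc. So (a−ε)₊ ≾ b over D for every ε.

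(3) Suppose sr(A) ≤ n, that is, left invertible columns are dense in Aⁿ. Let z ∈ Dⁿ and ε > 0. For a left invertible z′ ∈ Aⁿ close enough to z, the isometry w = z′|z′|⁻¹ satisfies ‖z\*w − |z|‖ < ε. It therefore solves
$$\varepsilon^2w^*w-(z^*w-|z|)^*(z^*w-|z|)\gg0 .$$
Now take a solution w over D. It is left invertible. Put L = (w\*w)⁻¹w\* and d = z\*w − |z|. Then ‖dL‖ ≤ ε‖wL‖ ≤ ε. The row t = z\* − dL + δL satisfies tw = |z|+δ. For small δ > 0, the column t\* is thus left invertible and within 2ε of z. ∎

## 3. Adjoining a projection

Let a, b, f ∈ D be positive, with f ≤ 1, fa = a and fb = 0. Then ab = 0. Let D[a,b] be the universal C\*-algebra generated by D and a projection p with
$$pa=a,\qquad pb=0 .$$
Every representation of D extends to D[a,b], by letting p project onto the closed range of a. Hence D ⊂ D[a,b].

**Proposition 3.1.** The inclusion D ⊂ D[a,b] is conservative.

*Proof.* Fix P, Q and G, where we may assume P ≠ 0. Consider a program on P with 𝒱 = {p}, so that Yᵢ = Zᵢ = 1. Put zᵢ = ℓᵢ − yᵢ. Then
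$$y_i\Gamma_n=p\,\ell_i\Gamma_n,\qquad z_i\Gamma_n=(1-p)\ell_i\Gamma_n .$$
For H ∈ Mₙ(ℂ) and c ≥ 0, define a self-adjoint map on Xₙ over D by
$$B_n(H,c)=\operatorname{Re}\sum_{i,j=1}^nH_{ij}\,y_i^*z_j+c\sum_{i=1}^n\big(y_i^*b^2y_i+z_i^*a^2z_i\big).$$
Then Γₙ\*Bₙ(H,c)Γₙ = 0. Call a map W: Xₙ → Q over D *certified* if, for some H and c,
$$B_n(H,c)+G[y_0,W]\gg0. \tag{3.1}$$
Compressing by Γₙ shows that WΓₙ then solves G. By (P1) and openness, it suffices to prove the following two claims.

**Claim 1. If WΓₙ solves G, then W is certified.**

Suppose not. Consider the cone of all Bₙ(H,c) + tG[y₀,W] with c, t ≥ 0. It contains no element ≫ 0. For t > 0 this is our assumption, and for t = 0 it follows by compressing by Γₙ.

Lemma 2.1 gives a unit vector ξ ∈ Xₙℋ. Since H is arbitrary and the terms multiplied by c are positive,
$$\langle z_j\xi,y_i\xi\rangle=0,\qquad by_i\xi=0,\qquad az_j\xi=0\qquad(1\le i,j\le n).$$
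Also ⟨G[y₀,W]ξ,ξ⟩ ≤ 0.

Let p be the projection of ℋ onto the closed span of aℋ and y₁ξ, …, yₙξ. This subspace is orthogonal to bℋ and to every zⱼξ. So we obtain a representation of D[a,b] in which pℓᵢξ = yᵢξ. By (P2), ξ = Γₙξ₀ with ξ₀ = y₀ξ, and so ξ₀ ≠ 0. Then ⟨G[1,WΓₙ]ξ₀,ξ₀⟩ ≤ 0, a contradiction.

**Claim 2. If W is certified, then WΓₙ is joined through solutions to a solution over D.**

We use induction on n. For n = 0 there is nothing to prove. Let n ≥ 1. Since (3.1) is an open condition, we may assume λ := Hₙₙ ≠ 0. Put
$$y'=\sum_{i=1}^{n-1}\overline{(H_{in}/\lambda)}\,y_i,\qquad z'=\sum_{j=1}^{n-1}(H_{nj}/\lambda)\,z_j,\qquad H'_{ij}=H_{ij}-\frac{H_{in}H_{nj}}{\lambda}.$$
Then
$$\sum_{i,j=1}^{n}H_{ij}y_i^*z_j=\lambda(y_n+y')^*(z_n+z')+\sum_{i,j=1}^{n-1}H'_{ij}y_i^*z_j. \tag{3.2}$$

Let k = ℓₙ + y′ + z′, a map X_{n−1} → 1 over D. For T ∈ D[a,b], define the left invertible map
$$J_T=(1;\ Tk-y'):X_{n-1}\to X_n .$$
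It satisfies
$$(y_n+y')J_T=Tk,\qquad (z_n+z')J_T=(1-T)k,\qquad J_p\Gamma_{n-1}=\Gamma_n .$$
The last identity holds because py′Γ_{n−1} = y′Γ_{n−1} and pz′Γ_{n−1} = 0.

Call T *admissible* if
$$\operatorname{Re}\big(\lambda T^*(1-T)\big)=0,\qquad bT=0,\qquad a(1-T)=0 .$$
For admissible T we have byₙJ_T = −by′ and azₙJ_T = −az′. So (3.2) gives
$$J_T^*B_n(H,c)J_T=B_{n-1}(H',c)+c\big(y'^*b^2y'+z'^*a^2z'\big)\le B_{n-1}(H',c').$$
Here a suitable c′ ≥ c exists by the Cauchy–Schwarz inequality, since y′ and z′ are scalar combinations of the earlier yᵢ and zⱼ. Compressing (3.1) by J_T therefore gives
$$B_{n-1}(H',c')+G[y_0,WJ_T]\gg0 .$$
Hence WJ_TΓ_{n−1} solves G for every admissible T. If moreover T ∈ D, then WJ_T is certified for the program of length n−1. It remains to join p to an element of D through admissible elements.

Choose ω ∈ {iλ̄, −iλ̄} outside the negative real axis, and put
$$\gamma(t)=\frac{t}{t+(1-t)\omega}\qquad(0\le t\le1).$$
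Then γ is continuous, γ(0) = 0, γ(1) = 1, and
$$\operatorname{Re}\big(\lambda\overline{\gamma(t)}(1-\gamma(t))\big)=\frac{t(1-t)\operatorname{Re}(\lambda\omega)}{|t+(1-t)\omega|^2}=0 .$$
For s ∈ [0,1], the positive contraction gₛ = (1−s)p + sf satisfies agₛ = a and bgₛ = 0. By functional calculus, Tₛ = γ(gₛ) is admissible. Finally, T₀ = p and T₁ = γ(f) ∈ D. ∎

## 4. Keeping the algebra simple

Let F = D[0,0], the algebra obtained by freely adjoining a projection p. For self-adjoint s ∈ D and δ > 0, let I(s,δ) be the ideal of F generated by
$$(1-p)(s-\delta)_+\quad\text{and}\quad p(-s-\delta)_+ .$$
A representation of F kills I(s,δ) exactly when p is 1 on the spectral subspace of s for (δ,∞) and 0 on that for (−∞,−δ). We have
$$F/I(s,\delta)=D[(s-\delta)_+,(-s-\delta)_+].$$
So D ⊂ F/I(s,δ) is conservative, by Proposition 3.1 with f a function of s.

In this section D is simple and infinite-dimensional. A *polynomial* is a finite sum of expressions d₀td₁t⋯td_k, where the dᵢ lie in D and t is a noncommuting variable.

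**Lemma 4.1.** Given s, δ and a polynomial q, there are s′ and δ′ such that I′ = I(s′,δ′) contains I(s,δ) and one of the following holds:

* (a) ‖q(p)+I′‖ ≤ 2;
* (b) ‖q(p)+J‖ ≥ 1 for every proper ideal J ⊃ I′.

*Proof.* If (a) holds for I(s,δ/2), we are done. Otherwise there are a representation ρ of F on a separable space 𝒦, killing I(s,δ/2), and a unit vector ξ with ‖ρ(q(p))ξ‖ > 2.

By telescoping, there are finitely many polynomials qⱼ and q′ⱼ with
$$q(t)-q(t')=\sum_j q'_j(t)(t-t')q_j(t'). \tag{4.1}$$
Choose L ≥ 6‖q′ⱼ(p)‖ for all j.

Take continuous functions f₀, g₀: ℝ → [0,1] as follows. The function f₀ is 0 on (−∞,−δ/2] and 1 on [δ/2,∞). The function g₀ is 1 on [−δ/2,δ/2] and 0 outside (−δ,δ). Put f = f₀(s) and g = g₀(s). The self-adjoint contraction T = ρ(p−f) vanishes on the spectral subspace of ρ(s) for the complement of [−δ/2,δ/2]. Hence
$$\rho(p)=\rho(f)+\rho(g)T\rho(g).$$

Represent D irreducibly on ℋ. This representation is faithful, and its image contains no nonzero compact operator. By Voiculescu's theorem [Vo], there are isometries Vₘ: 𝒦 → ℋ with ‖dVₘ − Vₘρ(d)‖ → 0 for all d ∈ D. The bounded sequence eₘ = f + gVₘTVₘ\*g then satisfies ‖eₘVₘ − Vₘρ(p)‖ → 0. So for every polynomial h,
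$$\|h(e_m)V_m\xi\|\to\|\rho(h(p))\xi\| .$$
For h = (t−t²)qⱼ(t), this limit is zero.

By Kaplansky's density theorem, VₘTVₘ\* is a strong limit of self-adjoint contractions r ∈ D. Polynomials are strongly continuous on bounded sets. Choosing first m and then r, we obtain a self-adjoint element e = f + grg of D and a unit vector η = Vₘξ with
$$\|q(e)\eta\|>2,\qquad L\sum_j\|(e-e^2)q_j(e)\eta\|<1. \tag{4.2}$$

Put I′ = I(2e−1, 1/2), and consider any representation of F that kills I′. There p is 1 on the spectral subspace of e for (3/4,∞), and 0 on that for (−∞,1/4). Since e(s−δ)₊ = (s−δ)₊ and e(−s−δ)₊ = 0, the representation kills I(s,δ). Thus I′ ⊃ I(s,δ).

These two spectral subspaces, and the one for [1/4,3/4], reduce both p and e. On the first two, |p−e| ≤ (4/3)|e−e²|. On the third, ‖p−e‖ ≤ 1 and e−e² ≥ 3/16. Therefore every vector ζ satisfies
$$\|(p-e)\zeta\|\le6\|(e-e^2)\zeta\|. \tag{4.3}$$

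Now let J ⊃ I′ be a proper ideal. Since D is simple, it embeds in F/J. Extend the vector state of η from D to F/J, and let ζ be the GNS vector. Then ‖dζ‖ = ‖dη‖ for all d ∈ D. By (4.1), (4.3) and (4.2),
$$\|q(p)\zeta\|\ge\|q(e)\zeta\|-L\sum_j\|(e-e^2)q_j(e)\zeta\|>1 .$$
So (b) holds. ∎

**Proposition 4.2.** For every s and δ there is an increasing sequence of ideals Iₖ = I(sₖ,δₖ) ⊃ I(s,δ) whose closed union I has the following properties: F/I is simple, and D ⊂ F/I is conservative.

*Proof.* Choose a dense sequence (xₖ) in F consisting of polynomials in p. Apply Lemma 4.1 successively to x₁, x₂, … to obtain the Iₖ. By Lemma 2.2, D → F/I is a conservative inclusion.

Suppose that J ⊋ I is a proper ideal. Choose y ∈ J with ‖y+I‖ = 3, and k with ‖xₖ−y‖ < 1. Then ‖xₖ+Iₖ‖ > 2 and ‖xₖ+J‖ < 1. This contradicts both alternatives of Lemma 4.1. ∎

## 5. Proof of Theorem A

If D is finite-dimensional, take A = D. Otherwise let h ∈ D be self-adjoint and let ε > 0. In the general case put D′ = F/I(h,ε). In the simple case let D′ be the simple quotient of this algebra given by Proposition 4.2. In both cases D′ is separable and D ⊂ D′ is conservative.

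Put a = (h−ε)₊ and b = (−h−ε)₊. In D′ we have a = pap and b = (1−p)b(1−p). So
$$h'=(a+\varepsilon p)-(b+\varepsilon(1-p))$$
is self-adjoint and invertible, and ‖h−h′‖ ≤ 2ε.

Every tracial state τ of D extends to D′. To see this, send p to the spectral projection of π_τ(s) for (0,∞). This defines a homomorphism F/I(s,δ) → π_τ(D)″. Hence the tracial states of F that extend τ and vanish on I(s,δ) form a nonempty weak\*-compact set. This settles the general case. In the simple case, intersect these sets along the increasing sequence Iₖ.

Iterate to obtain D = D₀ ⊂ D₁ ⊂ ⋯. By diagonal enumeration, arrange that every pair (h, 1/m) is treated at some stage, where m ≥ 1 and h lies in a fixed countable dense subset of the self-adjoint part of some Dₖ.

The limit A is separable and has real rank zero. It is simple if all Dₖ are, and tracial states of D extend to it. The inclusion D ⊂ A is conservative by Lemma 2.2, so Lemma 2.3 gives (1)–(4). ∎

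## 6. Adjoining a unitary

Keep the notation of Theorem B. Put E = D⟨u⟩ and M = V(D)/([R]=[S]). Let π_∞ be a countably infinite multiple of a faithful separable representation of D. In π_∞, both R and S have infinite rank. So π_∞ extends to E, and D ⊂ E.

**Proposition 6.1.** Let P, Q be projections over D, and let w: P → Q be left invertible over E. There is a projection N over D such that [coker w] = [N] in V(E) and [P]+[N] = [Q] in M.

*Proof.* We may assume P ≠ 0. By (P1), we may also assume that w = WΓₙ for a program with 𝒱 = {u,u\*}. Put (αᵢ,βᵢ) = (ℓᵢ,yᵢ) if vᵢ = u, and (αᵢ,βᵢ) = (yᵢ,ℓᵢ) if vᵢ = u\*. Then uαᵢΓₙ = βᵢΓₙ. For Hermitian H ∈ Mₙ(ℂ), define
$$B_n(H)=\sum_{i,j=1}^nH_{ij}(\alpha_i^*\alpha_j-\beta_i^*\beta_j).$$
Then Γₙ\*Bₙ(H)Γₙ = 0. Call W *certified* if, for some H,
$$B_n(H)+W^*W\gg0. \tag{6.1}$$
This implies that WΓₙ is left invertible.

Conversely, our W is certified. Otherwise, as in Claim 1, Lemma 2.1 gives a unit vector ξ ∈ Xₙℋ such that Wξ = 0 and the families (αᵢξ) and (βᵢξ) have the same Gram matrix. Add π_∞ to the representation. The assignment αᵢξ ↦ βᵢξ then extends to a unitary Rℋ → Sℋ, which defines a representation of E. By (P2), ξ = Γₙy₀ξ. So y₀ξ is a nonzero vector killed by w, a contradiction.

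We now prove the conclusion for all certified W and all Q, by induction on n. For n = 0, take N = coker W.

For n ≥ 1 we may assume λ = Hₙₙ ≠ 0. Define H′ as in Section 3, and put
$$\tilde\alpha=\alpha_n+\sum_{j=1}^{n-1}(H_{nj}/\lambda)\alpha_j,\qquad \tilde\beta=\beta_n+\sum_{j=1}^{n-1}(H_{nj}/\lambda)\beta_j .$$
Set
$$(\eta,k,\mu)=\begin{cases}(\tilde\beta,\tilde\alpha,-\lambda)&\text{if }v_n=u,\\ (\tilde\alpha,\tilde\beta,\lambda)&\text{if }v_n=u^*.\end{cases}$$
Then k and m := η − yₙ are maps on X_{n−1} over D. Completing the square gives
$$B_n(H)=B_{n-1}(H')+\mu(\eta^*\eta-k^*k),\qquad \eta\Gamma_n=v_nk\Gamma_{n-1}.$$

Write W = W₀ + W₁η, with W₀: X_{n−1} → Q and W₁: Yₙ → Q over D. For any t: X_{n−1} → Yₙ over E, compressing (6.1) by (1; t−m) gives
$$B_{n-1}(H')+\mu(t^*t-k^*k)+(W_0+W_1t)^*(W_0+W_1t)\gg0. \tag{6.2}$$
Take t = svₙk with s ≥ 0, and compress by Γ_{n−1}. This shows that
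$$w_s=(W_0+sW_1v_nk)\Gamma_{n-1}$$
is left invertible whenever μ(s²−1) ≤ 0. Note that w₁ = w.

*Case μ > 0.* The path wₛ, for 0 ≤ s ≤ 1, joins W₀Γ_{n−1} to w. By (6.2) with t = 0, the map W₀ is certified. Apply the induction hypothesis.

*Case μ < 0.* Compressing (6.1) to the summand Yₙ gives μ + W₁\*W₁ ≫ 0. So W₁ is left invertible over D. Put L = (W₁\*W₁)⁻¹W₁\* and Q′ = coker W₁. The map (L; Q′): Q → Yₙ⊕Q′ is invertible. Thus Q contains a copy of Yₙ, which we may topple to Zₙ:
$$[Q]=[Y_n]+[Q']=[Z_n]+[Q']\quad\text{in }M.$$
Define W′ = (k; Q′W₀): X_{n−1} → Zₙ⊕Q′. With t = −LW₀, inequality (6.2) implies
$$B_{n-1}(H')+\max(1,|\mu|)\,W'^*W'\gg0 .$$
So W′ is certified. Consider the path
$$(v_nk+rLW_0;\ Q'W_0)\,\Gamma_{n-1}\qquad(0\le r\le1).$$
For r > 0 it equals (r⊕1)(L; Q′)w_{1/r}. For r = 0 it equals (vₙ⊕1)W′Γ_{n−1}. All these maps are left invertible. Hence w and W′Γ_{n−1} have equivalent cokernels. Apply the induction hypothesis to W′. ∎

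**Proof of Theorem B.** Suppose projections P, Q over D are equivalent over E. Apply Proposition 6.1 to a unitary P → Q. Then N = 0, so [P] = [Q] in M. This proves injectivity.

For surjectivity we use Thomsen's theorem [T, Theorem 2.7], also stated in [AG, Theorem 5.1]. For separable C\*-algebras D₁, D₂ with a common finite-dimensional subalgebra B, it gives an exact sequence
$$K_0(D_1)\oplus K_0(D_2)\to K_0(D_1*_BD_2)\to K_1(B)=0 ,$$
where the amalgamated free product is the full one.

Let X = 1⊕R⊕S. The three summands span a copy of ℂ³ in End_D(X), and
$$\operatorname{End}_E(X)\cong\operatorname{End}_D(X)*_{\mathbb C^3}(\mathbb C\oplus M_2(\mathbb C)).$$
Indeed, a representation of either side amounts to a representation of D together with a unitary Rℋ → Sℋ. Since K₀(ℂ³) → K₀(ℂ⊕M₂(ℂ)) is onto, it follows that K₀(D) → K₀(E) is onto.

So for any projection T over E there are P, Q over D with [T] = [Q]−[P] in K₀(E). After adding a common identity matrix to P and Q, we have T⊕P ∼ Q. Then T is equivalent to the cokernel of an isometry P → Q over E. By Proposition 6.1, [T] comes from V(D). ∎

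A *finitely separated graph* (Λ,C) is a directed graph together with a partition C_v of the edges leaving each vertex v into nonempty finite sets. The monoid M(Λ,C) is generated by the vertices, with relations v = Σ_{e∈X} r(e) for X ∈ C_v. The algebra C\*(Λ,C) is universal for orthogonal vertex projections and unitary rows (e)_{e∈X}: ⊕_{e∈X} r(e) → v, one for each X ∈ C_v.

**Corollary 6.2 (the Ara–Goodearl conjecture).** The natural map M(Λ,C) → V(C\*(Λ,C)) is an isomorphism. Every conical commutative monoid is V(D) for some C\*-algebra D. If the monoid is countable and has an order unit m ≠ 0, then D can be taken separable and unital, with [1] = m.

*Proof.* For a finite graph, start with ℂ^{Λ⁰} and apply Theorem B once for each X. A general graph is the directed union of its finite subgraphs made of whole classes X. Both sides commute with this limit; see [AG, Proposition 1.6].

Given a conical monoid, take its nonzero elements as vertices. For each pair x, y of vertices, add a class of two edges from x+y, one to x and one to y. Then M(Λ,C) is the given monoid. For the last claim, take the corner at the vertex m. ∎

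The relations of a vertex weighted Leavitt path algebra likewise specify unitaries ⊕_{s(e)=v} r(e) → v^{⊕w(v)}. So Theorem B also shows that the realization of conical sandpile monoids in [AH, Theorem 6.1] survives passage to the enveloping C\*-algebra.

## 7. Proof of Theorem C

**(1)** Combine Corollary 6.2 with Theorem A. For an explicit example, let D be the universal C\*-algebra generated by the entries of a unitary 2×3 matrix. By Theorem B, V(D) is the sandpile monoid {0, x, 2x} with 3x = 2x. In V(A), the distinct elements x and y = 2x satisfy 2x = x+y = 2y.

**(2)** By [R1], there is a separable simple C\*-algebra with a nonzero finite projection q and an infinite projection. By simplicity, some multiple of q is infinite. Let D be the corner at the largest finite multiple of the form 2ᵏq, and put x = [1_D].

An infinite projection in a simple C\*-algebra is properly infinite [C]. Hence 2x ≰ x, while 2x = 4x+r for some r. Both statements hold in the simple algebra A given by Theorem A. By [C] again, A is finite, and M₂(A) is infinite. The element y = 3x+r satisfies 2x = x+y = 2y. It differs from x because y ≥ 2x.

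**(3)** By [V1], there are a simple unital AH algebra D and g ∈ K₀(D) such that g is not positive, but ng is positive and nonzero for some n ≥ 1. Unital AH algebras have tracial states. So the simple algebra A of Theorem A has one.

Write g = [P]−[Q]. If g were positive in K₀(A), then [Q]+k[1] ≤ [P]+k[1] in V(A) for some k. The same would then hold in V(D), which is false. Hence g is not positive in K₀(A), and Q is not subequivalent to P over A.

On the other hand, ng is the class of a nonzero projection. So τ(Q) < τ(P) for every normalized quasitrace τ on the simple algebra A. Thus weak unperforation and strict comparison both fail.

**(4)** Apply Theorem A to a simple unital AH algebra of stable rank at least two [V2].

**(5)** Write **1** = [1]. We use [AGOP, Theorem 3.2]: an exchange ring has stable rank at most n if and only if, in its V-monoid,
$$n\mathbf 1+c=\mathbf 1+d\ \Longrightarrow\ \text{there is }e\text{ with } n\mathbf 1=\mathbf 1+e\text{ and }d=c+e. \tag{$*_n$}$$
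For C\*-algebras, the algebraic and topological stable ranks agree [HV].

For n = 1 take A = ℂ. Let n ≥ 2. By Corollary 6.2, choose a separable unital D with
$$V(D)=\langle x,y\mid(2n-1)x=2x+y\rangle,\qquad\mathbf 1=2x .$$
In the V-monoid of any unital algebra, call c *large* if (n−1+k)**1** ≤ c+k**1** for some k ≥ 0. Then
$$x\not\le y\quad\text{and}\quad y\text{ is not large}. \tag{7.1}$$
The first statement holds because the defining relation cannot be applied to y. The second follows from the homomorphism to ℕ given by x ↦ 1, y ↦ 2n−3.

Let D′ ⊃ D be any separable algebra satisfying (7.1). In V(D′), write c ≈ d if c = d, or if c and d are large and c+k**1** = d+k**1** for some k. This is a congruence. The classes of 0 and y are singletons, since neither is large.

Applying Theorem B countably many times gives a separable D″ ⊃ D′ with V(D″) = V(D′)/≈. Property (7.1) persists, because the class of y is a singleton and ≈ only identifies stably equal elements. The extension given by Theorem A also preserves (7.1).

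Alternate these two constructions and let A be the limit. Then A has real rank zero and satisfies (7.1). Moreover, stably equal large elements of V(A) are equal. Thus n**1**+c = **1**+d implies d = (n−1)**1**+c, which gives (∗ₙ). But (n−1)**1**+x = **1**+y and x ≰ y, so (∗ₙ₋₁) fails. Hence sr(A) = n.

**(6)** Let D = C(S³), whose unitary group is connected. By [BDF], there is a unital homomorphism σ from D to the Calkin algebra which is nonzero on K₁. Construct A as in Section 5, using the algebra F/I(h,ε) at every step.

The homomorphism σ extends across each step. Indeed, lift σ(h) to a self-adjoint operator, and send p to the class of its spectral projection for (0,∞). So σ extends to A, and K₁(A) ≠ 0. By Theorem A(4), U(A) is connected. ∎
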